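\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\mathbb{Q}_{\ell}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
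\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{motivatingquestion}[theorem]{Motivating Question}

\begin{document}

\title{Jumping loci and rational points on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complete intersection of Fano index at least $3$ over a global function field, for example a hypersurface of degree $d$ in at least $d+3$ variables. We prove the Manin--Peyre conjecture for $X$, with equidistribution and a power saving, when the characteristic $p$ is large in terms of the degrees and the dimension and the constant field has at least $p^{p}$ elements. The genus of the field and the coefficients of $X$ are arbitrary. In particular $X$ satisfies the Hasse principle and weak approximation. The proof turns codimension bounds for jumping loci into point counts by means of a Frobenius-twisted delta method.
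\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be the function field of a smooth projective geometrically connected curve $B$ of genus $g$ over $\FF_{q}$. Let $X \subset \PP^{n-1}_{K}$ be a smooth complete intersection defined by forms $F = (F_{1},\ldots,F_{c})$ of degrees $d_{i} \geq 2$, and let $r = n - \sum d_{i}$ be its index. If $X$ is Fano of dimension at least $3$, a conjecture of Colliot-Th\'el\`ene predicts the Hasse principle and weak approximation for $X$. The conjectures of Manin and Peyre (\cite{FMT89,Pey95,Pey12}) go further and predict the number of rational points of given height.

Most known cases come from the circle method. For forms of degree $d$, the analogues of Birch's theorem \cite{Bir62} in \cite{Lee11,BVY24,HL24,Bur26} require exponentially many variables. Hase-Liu \cite{HL26a} recently reduced this to quadratically many. For diagonal forms the method of Sawin \cite{Saw26} does better, and \cite{HL26b} reaches $n > 2d$ in Waring's problem. This is the square-root barrier, and half of the Fano range lies beyond it.

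The geometric theory has no such barrier. Lehmann, Riedl and Tanimoto \cite{LRT24} consider a vector bundle on any complex Fano variety. They show that the curves on which its Harder--Narasimhan slopes jump have linearly large codimension, unless they come from an accumulating map. This gives a geometric counterpart of the conjectures of \cite{Pey17} on free points. However, it concerns only dimensions and only characteristic $0$.

\begin{motivatingquestion} \label{ques}
Can codimension bounds for jumping loci be used to count rational points over a fixed global field?
\end{motivatingquestion}

We answer Motivating Question \ref{ques} for all smooth complete intersections of index $r \geq 3$, over global function fields of large characteristic with a large constant field.

\subsection{Main result}

We first recall the expected constant. For a place $w$ of $K$ we write $\OO_{w} \subset K_{w}$ for the completions, $\pi_{w}$ for a uniformizer, $\FF_{w}$ for the residue field and $q_{w}$ for its size. We normalize Haar measure by $\vol(\OO_{w}) = 1$. The height of a point of $\PP^{n-1}(K)$ is $\hgt(x) = \log_{q} \prod_{w} \max_{i} |x_{i}|_{w}$.

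\begin{definition}
The local density of a compact open set $\Omega_{w} \subset K_{w}^{n}$ is
\begin{equation*}
\fS_{w}(\Omega_{w}) = \lim_{j \to \infty} q_{w}^{cj} \vol \{ y \in \Omega_{w} \mid F(y) \in \pi_{w}^{j}\OO_{w}^{c} \}.
\end{equation*}
This defines a measure on the primitive vectors $y \in \OO_{w}^{n}$ with $F(y)=0$. Let $\tau_{w}$ be its pushforward to $X(K_{w})$. Writing $h_{K}$ for the class number, the Tamagawa measure on $X(\Aff_{K})$ is
\begin{equation*}
\tau = \frac{h_{K}}{q-1} \, q^{(n-c)(1-g)} \prod_{w} \tau_{w}.
\end{equation*}
\end{definition}

This is Peyre's measure, with the convergence factors $1 - q_{w}^{-1}$ absorbed into $\tau_{w}$.

\begin{theorem} \label{theo:main}
Fix $n$ and $d_{1},\ldots,d_{c} \geq 2$ such that $r = n - \sum d_{i} \geq 3$. There is a constant $p_{0}$ with the following property.

Let $K$ be a global function field of characteristic $p \geq p_{0}$ whose constant field has $q \geq p^{p}$ elements. Let $X \subset \PP^{n-1}_{K}$ be any smooth complete intersection of multidegree $(d_{1},\ldots,d_{c})$. Then there is a dense open subset $U \subset X$ such that for every open and closed subset $W \subset X(\Aff_{K})$ we have
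\begin{equation*}
\# \{ x \in U(K) \cap W \mid \hgt(x) = e \} = \tau(W) q^{re} + O(q^{(r-\delta)e})
\end{equation*}
as $e \to \infty$, for some $\delta > 0$.
\end{theorem}

The hypotheses on $p$ and $q$ do not involve the genus of $K$, the coefficients of $X$, or its places of bad reduction. Only $\delta$ and the implied constant depend on these data and on $W$. The open set $U$ cannot be omitted, since $X$ may contain linear spaces with more than $q^{re}$ points of height $e$.

\begin{remark}
We do not treat index $1$ or $2$. There the statement must be modified, as the split quadric surface shows. The constant $p_{0}$ is not explicit. We regard the condition $q \geq p^{p}$ as an artifact of the method.
\end{remark}

\subsection{Applications}

Every non-empty open subset of $X(\Aff_{K})$ has positive measure. Thus Theorem \ref{theo:main} immediately gives:

\begin{corollary} \label{coro:hasse}
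Let $K$ be as in Theorem \ref{theo:main}. Every smooth complete intersection of multidegree $(d_{1},\ldots,d_{c})$ in $\PP^{n-1}_{K}$ satisfies the Hasse principle and weak approximation.
\end{corollary}

For comparison, the $C_{2}$ property gives a rational point once $n > \sum d_{i}^{2}$. Tian \cite{Tia17} proves the Hasse principle for cubics and for intersections of two quadrics in at least $6$ variables, and \cite{BV15} proves weak approximation for cubics in at least $8$ variables over $\FF_{q}(t)$. These results need only mild conditions on the field. For zero-cycles, a local-global principle in much greater generality is proved in \cite{TX26}.

\subsection{Strategy}

We must count vectors $x$ of functions of degree $e$ on $B$ such that $F(x) = 0$. As in the delta method of \cite{DFI93}, we detect the vanishing of $F(x)$ through its divisors. We consider the variety of triples $(x,D,h)$ satisfying
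\begin{equation} \label{eq:auxintro}
F(x) = D^{p}h,
\end{equation}
where $D$ has degree $m \approx e/2p$. The triples with $D = 0$ count the solutions we want. Those with $D \neq 0$ count solutions of congruences, which can be done exactly. If the value of $D$ at one place is equidistributed on this variety, then comparing the two counts yields the Hardy--Littlewood formula.

We prove this equidistribution by bounding the support of a complex of vanishing cycles, in the spirit of Hooley and Katz \cite{Hoo91} and of \cite{BS20,Saw26}. We first rescale $B$ around one point. This degenerates \eqref{eq:auxintro} to an equation for rational curves through a general point of a single fiber of $X$. (A related localization at a point is used in \cite{JLR26}.) The genus and the bad fibers then cost only a bounded number of dimensions.

Suppose such a rational curve does not lie in a jumping locus, and let $P$ be a function vanishing at its base points. Replacing $D$ by $D + tP$ changes $D^{p}$ by $t^{p}P^{p}$, and we can absorb this change by moving $x$. Thus there are no vanishing cycles unless the curve jumps or has about $m$ base points. Frobenius is used here so that each base point imposes just one condition on $P$. This is what takes us past the square-root barrier.

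Finally we must bound the jumping loci in characteristic $p$. In characteristic $0$ we combine \cite{LRT24} with the recent preprint \cite{Xu26}. A subadditivity argument then shows that the bound in one large degree implies a bound in all degrees, so that only finitely many characteristics are lost.

\section{Background}

We fix $n$ and $d_{1},\ldots,d_{c} \geq 2$ with $c \geq 1$ and $r \geq 3$, and we set $d = \max d_{i}$. All complete intersections are smooth and of this type. They have dimension at least $3$, so over $\mathbb{C}$ they are simply connected and have Picard rank $1$. Cohomology is geometric \'etale cohomology with coefficients in $\Ql$.

\subsection{Cones}

A \emph{cone} is a closed subscheme of an affine space which is homogeneous for positive weights on the coordinates. Every irreducible component of a cone contains the origin. By Krull's theorem, imposing $j$ homogeneous equations of positive weight therefore lowers the dimension by at most $j$. We use this repeatedly.

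\subsection{Rational curves}

Let $X = \{ F = 0 \}$ be a complete intersection over an algebraically closed field $k$ and let $J$ be the $c \times n$ Jacobian matrix of $F$. The bundle
\begin{equation*}
\cE = \ker \left( J : \OO_{X}(1)^{n} \to \textstyle\bigoplus_{i} \OO_{X}(d_{i}) \right)
\end{equation*}
has rank $n-c$ and determinant $\OO_{X}(r)$. It is the extension $0 \to \OO_{X} \to \cE \to T_{X} \to 0$ defined by the hyperplane class. For $f : \PP^{1} \to X$ we let $\mu(f)$ denote the smallest degree of a summand of $f^{*}\cE$.

\begin{notation} \label{nota:Q}
For $U \subset X$ let $\widehat{U}$ be the set of non-zero vectors lying over $U$. For $\xi \in \widehat{X}$ define the scheme
\begin{equation*}
Q_{e}(\xi) = \{ x \in k[z]^{n} \mid \deg x \leq e, \ x(0) = \xi, \ F(x) = 0 \}.
\end{equation*}
It is a cone when the coefficient of $z^{j}$ has weight $j$. The vectors of degree exactly $e$ with coprime entries form an open subscheme $\Mor_{e}(\xi)$. This is the space of degree $e$ morphisms $f : \PP^{1} \to X$ with $f(0) = [\xi]$, and its tangent space at $f$ is $H^{0}(f^{*}\cE(-1))$.

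Every $x \in Q_{e}(\xi)$ can be written uniquely as $x = Tx'$, where $x' \in \Mor_{e-\beta}(\xi)$ for some $\beta \geq 0$ and $T$ is a polynomial of degree at most $\beta$ with $T(0) = 1$. We call $\beta$ the number of base points of $x$. The locus with $\beta$ base points has dimension $\dim \Mor_{e-\beta}(\xi) + \beta$.
\end{notation}

\subsection{Results on Fano varieties}

Let $X$ be a smooth complex Fano variety. A generically finite non-birational morphism $\psi : Y \to X$ from a smooth projective variety is \emph{accumulating} if $K_{Y} - t\psi^{*}K_{X}$ is not pseudo-effective for any $t < 1$. We need the following case of the main theorem of \cite{LRT24} for Fano varieties.

\begin{theorem}[{\cite[Theorem 7.4]{LRT24}}] \label{theo:lrt}
Let $X$ be a smooth complex Fano variety of Picard rank $1$ and let $\cE$ be a vector bundle on $X$. There are increasing affine linear functions $S_{1},S_{2}$ with the following property. Consider a subvariety of $\mathcal{M}_{0,0}(X)$ whose general member $f$ is birational onto its image. Let $\mu$ be the largest difference between a slope of $f^{*}\cE$ and the corresponding Harder--Narasimhan slope of $\cE$ with respect to $f_{*}[\PP^{1}]$. Then either the subvariety has codimension at least $\min \{ S_{1}(\deg f), S_{2}(\mu) \}$, or its evaluation map factors rationally through an accumulating morphism.
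\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Xu26}}] \label{theo:xu}
The smooth locus of a complex klt Fano variety contains a non-constant free rational curve.
\end{theorem}

\subsection{Betti numbers}

\begin{lemma} \label{lemm:betti}
If $V \subset \Aff^{N}$ is defined by $R$ equations of degree at most $d$, then $\sum_{i} \dim H^{i}_{c}(V) \leq 13(d+4)^{N+R+1}$.
\end{lemma}

\begin{proof}
Let $G_{1},\ldots,G_{R}$ be the equations. The hypersurface $\sum y_{i}G_{i} = 1$ in $\Aff^{N+R}$ is an affine space bundle over $\Aff^{N} \backslash V$. The sum of its compactly supported Betti numbers is at most $12(d+4)^{N+R+1}$ by \cite[Corollary of Theorem 1]{Kat01}.
\end{proof}

\section{Jumping loci in characteristic zero}

In this section $X$ is a complete intersection over $\mathbb{C}$. We show that the second alternative of Theorem \ref{theo:lrt} never occurs for dominant families. Let $\xi \in \widehat{X}$ be very general. Every rational curve $f$ through $[\xi]$ is free by \cite[Theorem II.3.11]{Kol96}, so $\mu(f) \geq 0$.

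\begin{lemma} \label{lemm:irred}
The scheme $\Mor_{e}(\xi)$ is smooth and irreducible of dimension $re$.
\end{lemma}

\begin{proof}
The cone $Q_{e}(\xi)$ is defined by $(n-r)e$ equations in $\Aff^{ne}$, so its components have dimension at least $re$. The tangent spaces of $\Mor_{e}(\xi)$ have dimension $re$, so this open subscheme is smooth. The same holds in smaller degrees. Hence the locus with $\beta \geq 1$ base points has dimension at most $re - (r-1)\beta \leq re - 2$. Thus $Q_{e}(\xi)$ is a complete intersection which is regular in codimension $1$. It is therefore normal, and since it is connected it is irreducible.
\end{proof}

\begin{proposition} \label{prop:nocovers}
There is no dominant accumulating morphism $\psi : Y \to X$.
\end{proposition}

\begin{proof}
Suppose that $\psi$ exists. Its ramification divisor $R = K_{Y} - \psi^{*}K_{X}$ is effective and not big. Choose $\Delta \sim_{\mathbb{Q}} -\psi^{*}K_{X}$ with $(Y,\Delta)$ klt. Since $\Delta$ is big, \cite{BCHM10} gives a good minimal model of $(Y,\Delta)$. Its Iitaka fibration has positive relative dimension, and the canonical divisor is not pseudo-effective on the general fiber. By \cite[Corollary 1.3.3]{BCHM10} a relative MMP for the canonical divisor ends with a Mori fiber space. We obtain a birational contraction $Y \dashrightarrow Y'$ and a fibration of $Y'$ whose general fiber is a klt Fano variety on which $K_{Y'} + \Delta'$ is numerically trivial.

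By Theorem \ref{theo:xu} the smooth locus of this fiber contains a free rational curve. This curve is also free in the smooth locus of $Y'$. A general deformation avoids any given subset of codimension $2$, so it lifts to a free curve on $Y$ of $R$-degree $0$. Thus a general point of $Y$ lies on a rational curve disjoint from $R$. Let $e \geq 1$ be the degree of its image in $X$.

Since $\psi$ is \'etale on $Y \backslash R$, for each $y \in \psi^{-1}([\xi])$ a non-empty open set of maps in $\Mor_{e}(\xi)$ lift to curves in $Y \backslash R$ through $y$. By Lemma \ref{lemm:irred} a single map $f$ lifts through every $y$. The lifts differ at $0$, hence everywhere. So $\psi$ has $\deg \psi$ distinct \'etale preimages over each point of $f(\PP^{1})$, and $f$ avoids the branch locus of the Stein factorization of $\psi$. But this branch locus is a non-zero divisor because $X$ is simply connected, and it is ample because $X$ has Picard rank $1$. This is a contradiction.
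\end{proof}

\begin{corollary} \label{coro:char0}
Fix an integer $a$. For all large $e$, the locus $\{ \mu(f) < a \}$ has codimension at least $a$ in $\Mor_{e}(\xi)$.
\end{corollary}

\begin{proof}
If $f$ is very free then $f^{*}\cE$ is a non-split extension of an ample bundle by $\OO$, so it is ample. A general such curve avoids any given subset of codimension $2$. Hence all Harder--Narasimhan slopes of $\cE$ are positive. For curves of degree $e$ they are at least $\mu_{0}e$ for some $\mu_{0} > 0$.

Since $\xi$ is very general, it suffices to bound the codimension of each dominant component of $\{ \mu(f) < a \}$ in $\mathcal{M}_{0,0}(X,e)$. If its general member is birational onto its image, then Theorem \ref{theo:lrt} and Proposition \ref{prop:nocovers} give the bound $\min \{ S_{1}(e), S_{2}(\mu_{0}e - a) \}$. Otherwise the general member is a $j$-fold cover of a free curve for some $j \geq 2$, and the codimension is at least
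\begin{equation*}
re - \left( \frac{re}{j} + 2j - 2 \right) = (j-1)\left( \frac{re}{j} - 2 \right) \geq \frac{e}{2}. \qedhere
\end{equation*}
\end{proof}

\section{Jumping loci in large characteristic}

Spreading out Corollary \ref{coro:char0} one degree at a time could exclude infinitely many primes. In this section we prove a bound which is uniform in the degree.

\begin{definition}
Let $0 < \epsilon < 1$. A vector $\xi \in \widehat{X}$ is \emph{$\epsilon$-good} if for all $e \geq 0$
\begin{equation*}
\dim \{ f \in \Mor_{e}(\xi) \mid \mu(f) \leq \epsilon e \} \leq (r-\epsilon)e + 1/\epsilon.
\end{equation*}
\end{definition}

If $\xi$ is $\epsilon$-good then $\dim \Mor_{e}(\xi) \leq re + 1/\epsilon$, since the tangent space has dimension $re$ wherever $\mu(f) \geq 0$.

\begin{theorem} \label{theo:charp}
There are constants $p_{1}$ and $\epsilon$, depending only on $n$ and the $d_{i}$, with the following property. Let $\mathcal{X}$ be a family of complete intersections over an integral Noetherian scheme of characteristic $p \geq p_{1}$. Then $\mathcal{X}$ has a non-empty open subset over which every geometric vector $\xi$ is $\epsilon$-good in its fiber.
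\end{theorem}

\subsection{A subadditive invariant}

For $x \in Q_{e}(\xi)$ and $l \geq 0$ set
\begin{equation*}
\kappa_{l}(x) = \dim \{ u \in k[z]^{n} \mid \deg u \leq l, \ J(x)u = 0 \}.
\end{equation*}
Removing the base points of $x$ does not change this space. If the resulting morphism $f$ has degree $e'$, then
\begin{equation} \label{eq:kappa}
\kappa_{l}(x) = h^{0}(f^{*}\cE(l-e')) = \chi(e',l) + h^{1}(f^{*}\cE(l-e')),
\end{equation}
where $\chi(e',l) = (n-c)(l+1) - d_{*}e'$ and $d_{*} = \sum (d_{i}-1)$. Note that $1 \leq d_{*} \leq n$. For a non-empty open set $U \subset X$ we define
\begin{equation*}
\phi_{\xi}(e,l) = \max_{j} \left( \dim \{ x \in Q_{e}(\xi) \mid \kappa_{l}(x) \geq j \} + \frac{j}{n} \right), \qquad \phi_{U}(e,l) = \max_{\xi \in \widehat{U}} \phi_{\xi}(e,l),
\end{equation*}
where the empty set has dimension $-\infty$.

\begin{lemma} \label{lemm:subadd}
For $e_{1},e_{2} \geq 1$ we have $\phi_{U}(e_{1}+e_{2},l_{1}+l_{2}) \leq \phi_{U}(e_{1},l_{1}) + \phi_{U}(e_{2},l_{2}) + n$.
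\end{lemma}

\begin{proof}
Set $e = e_{1}+e_{2}$ and $l = l_{1}+l_{2}$. Let $\xi \in \widehat{U}$ and let $Z$ be a component of $\{ \kappa_{l} \geq j \} \subset Q_{e}(\xi)$. The substitutions $x(z) \mapsto (1+tz)^{e}x(z/(1+tz))$ form a connected group preserving $\kappa_{l}$, so they preserve $Z$. They change the coefficient of $z^{e}$ to $t^{e}x(1/t)$, which lies in $\widehat{U}$ for general $t$. Hence for some $\xi' \in \widehat{U}$ the members of $Z$ with top coefficient $\xi'$ form a set $Z'$ of dimension at least $\dim Z - n$.

Consider pairs $(s,y)$ where $s \in k$ and
\begin{equation*}
y = \xi z_{1}^{e_{1}} + \sum_{0 \leq i < e_{1}} a_{i}z_{1}^{i} + \sum_{0 < i < e_{2}} b_{i}z_{2}^{i} + \xi' z_{2}^{e_{2}}
\end{equation*}
satisfies $F(y) = 0$ in $k[z_{1},z_{2}]/(z_{1}z_{2} - s)$. We also require that $J(y)u = 0$ has $j$ independent solutions with entries in the span of $1, z_{1},\ldots,z_{1}^{l_{1}}, z_{2},\ldots,z_{2}^{l_{2}}$. These conditions are closed. They are homogeneous when $z_{1}, z_{2}, y$ have weights $e_{2}, e_{1}, e_{1}e_{2}$, and then $s, a_{i}, b_{i}$ have positive weights. Thus the pairs form a cone.

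Multiplication by $z_{2}^{e_{1}}$ shows that the fiber $s=1$ contains a copy of $Z'$. So the fiber $s=0$ has dimension at least $\dim Z'$. Restricting to the two axes and reversing coefficients embeds this fiber in $Q_{e_{1}}(\xi) \times Q_{e_{2}}(\xi')$. Since $u$ is determined by its two restrictions, the image lies in the locus $\kappa_{l_{1}} + \kappa_{l_{2}} \geq j$. Therefore $\dim Z' + j/n \leq \phi_{U}(e_{1},l_{1}) + \phi_{U}(e_{2},l_{2})$.
\end{proof}

\subsection{Passing from one degree to all degrees}

Set $a = n(n+2)$. For $e_{0} > a$ and $l_{0} = e_{0} - a$, consider the inequality
\begin{equation} \label{eq:seed}
\phi_{\xi}(e_{0},l_{0}) \leq re_{0} + \chi(e_{0},l_{0})/n.
\end{equation}

\begin{lemma} \label{lemm:seed}
Over $\mathbb{C}$, the inequality \eqref{eq:seed} holds when $\xi$ is very general and $e_{0}$ is large.
\end{lemma}

\begin{proof}
Consider the locus with $\beta$ base points and set $e' = e_{0} - \beta$. It has dimension $re_{0} - (r-1)\beta$, while $\chi(e',l_{0}) \leq \chi(e_{0},l_{0}) + n\beta$. Since $\mu(f) \geq 0$, the term $h^{1}$ in \eqref{eq:kappa} is at most $na$. This term vanishes unless $e' > l_{0}$ and $\mu(f) < a$. By Corollary \ref{coro:char0} that happens only in codimension at least $a$.
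\end{proof}

\begin{lemma} \label{lemm:propagate}
In any characteristic, suppose that \eqref{eq:seed} holds for all $\xi \in \widehat{U}$. Then every $\xi \in \widehat{U}$ is $\epsilon$-good for $\epsilon \leq 1/(re_{0})$.
\end{lemma}

\begin{proof}
Let $e \geq 1$. Set $N = \lceil e/e_{0} \rceil$, $l = Nl_{0}$ and $\chi_{0} = \chi(e_{0},l_{0})$. Let $Z$ be the locus $\{ \mu(f) \leq N \}$ in $\Mor_{e}(\xi)$, viewed inside $Q_{Ne_{0}}(\xi)$. On $Z$ we have
\begin{equation*}
\kappa_{l} \geq \chi(e,l) + (e - l - N - 1) \geq N(\chi_{0} + a - n).
\end{equation*}
For the second inequality, note that the middle expression is non-increasing in $e$ and evaluate it at $Ne_{0}$. Lemma \ref{lemm:subadd} gives $\phi_{U}(Ne_{0},l) \leq N(re_{0} + \chi_{0}/n + n)$. Hence
\begin{equation*}
\dim Z \leq N(re_{0} + n + 1 - a/n) = N(re_{0} - 1) \leq re - e/e_{0} + re_{0}. \qedhere
\end{equation*}
\end{proof}

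\begin{proof}[Proof of Theorem \ref{theo:charp}]
Let $\mathcal{P}$ be the scheme over $\mathbb{Z}$ parametrizing the systems $F$ which define complete intersections. Let $Z \subset \mathcal{P}$ be an integral closed subscheme dominating $\operatorname{Spec} \mathbb{Z}$. Embed its function field in $\mathbb{C}$ and choose $e_{0}$ using Lemma \ref{lemm:seed}. The condition \eqref{eq:seed} is constructible in $(F,[\xi])$. So it holds on an open subset of the universal family over $Z$, and this subset meets every fiber over a dense open subset of $Z$.

By Noetherian induction, finitely many locally closed sets obtained in this way cover $\mathcal{P}$ away from finitely many primes. The generic point of the base of $\mathcal{X}$ maps to one of them, and so does a neighborhood of it. We conclude by Lemma \ref{lemm:propagate}, taking the smallest of the finitely many values $1/(re_{0})$.
\end{proof}

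\section{Vanishing cycles on cones}

Let $\lambda : Y \to \Aff^{\nu}$ be a morphism and set $Y' = \lambda^{-1}(0)$. Cup product with the pullback of the class of the origin defines a Gysin map
\begin{equation*}
H^{i}_{c}(Y')(-\nu) \to H^{i+2\nu}_{c}(Y).
\end{equation*}
It is Galois equivariant. Over an algebraic closure, any choice of linear coordinates on $\Aff^{\nu}$ factors it as a composition of $\nu$ Gysin maps for single functions. In this section we give a criterion for one such map to be an isomorphism. We work over $k = \overline{\FF}_{p}$.

\begin{definition}
Let $\cI$ be a cone and let $\sigma,\lambda$ be two coordinates of weight $1$. We say that $\cI$ is \emph{split} at a point of $\{ \lambda = 0 \}$ if, \'etale locally at this point, $\cI$ is a product $Z \times \Aff^{1}$ in which $\lambda$ is the second projection and $\sigma$ is pulled back from $Z$. The points of $\{ \lambda = 0 \}$ where $\cI$ is not split form a cone $\Sigma$.
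\end{definition}

\begin{proposition} \label{prop:gysin}
Set $Y = \cI \cap \{ \sigma = 1 \}$ and $Y' = Y \cap \{ \lambda = 0 \}$. Suppose that $\lambda : Y \to \Aff^{1}$ is a trivial fibration over $\Gm$ and that $\dim \cI + \dim \Sigma \leq i_{0}$. Then $H^{i}_{c}(Y')(-1) \to H^{i+2}_{c}(Y)$ is an isomorphism for $i \geq i_{0}+3$.
\end{proposition}

\begin{proof}
Let $\mathcal{C} \subset \cI \times \Aff^{1}_{t}$ be defined by $\lambda = t\sigma$. Let $\overline{Y} \to \Aff^{1}_{t}$ be its weighted projectivization. This is a projective morphism whose restriction to the open set $\sigma \neq 0$ is $\lambda : Y \to \Aff^{1}$. Let $\mathcal{F}$ be the extension by zero of $\Ql$ from $Y$ to $\overline{Y}$, and let $\mathcal{V}$ be its complex of vanishing cycles at $t=0$.

We claim that $\mathcal{V}$ is supported on the image of $\Sigma$. Near a split point, $\mathcal{C}$ is \'etale locally $Z \times \Aff^{1}_{t}$ and the pullback of $\mathcal{F}$ comes from $Z$. So it has no vanishing cycles there. Let $y$ be a coordinate of weight $j$ which is non-zero at the point, and let $\mathcal{C}_{y}$ be the slice $y=1$. The map $\Gm \times \mathcal{C}_{y} \to \mathcal{C} \cap \{ y \neq 0 \}$ is a $\mu_{j}$-torsor, hence is composed of an \'etale map and a universal homeomorphism. So there are no vanishing cycles at the corresponding points of $\mathcal{C}_{y}$. Finally, the chart $y \neq 0$ of $\overline{Y}$ is $\mathcal{C}_{y}/\mu_{j}$, and on it $\mathcal{F}$ is a direct summand of the pushforward of its pullback to $\mathcal{C}_{y}$. This proves the claim.

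Nearby cycles are right exact for the perverse $t$-structure by \cite[4.4.2]{BBD82}. Thus the support of $\mathcal{H}^{j}(\mathcal{V})$ has dimension at most $\dim \cI - j$, as well as at most $\dim \Sigma$. Adding these bounds shows that $H^{i}(\mathcal{H}^{j}(\mathcal{V})) = 0$ for $i + j > i_{0}$. By proper base change, the specialization map of $R^{i}\lambda_{!}\Ql$ at $0$ is an isomorphism for $i \geq i_{0}+2$. These sheaves are constant on $\Gm$, hence on $\Aff^{1}$.

The Gysin map is the value at $\mathcal{R} = R\lambda_{!}\Ql$ of a natural map $\mathcal{R}_{0}(-1)[-2] \to R\Gamma_{c}(\Aff^{1},\mathcal{R})$, which is an isomorphism for constant sheaves. Its cone is therefore unchanged if we truncate $\mathcal{R}$ to degrees at most $i_{0}+1$. So the cone lies in degrees at most $i_{0}+3$, and the statement follows.
\end{proof}

\section{The auxiliary variety} \label{sect:aux}

We return to a complete intersection $X$ over $K$. For a divisor $Z$ on $B$ we write $L(Z) = H^{0}(B,\OO(Z)) \subset K$. Let $\epsilon$ and $p_{1}$ be as in Theorem \ref{theo:charp} and set $b = n\sum d_{i}$. From now on we assume
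\begin{equation} \label{eq:pq}
p \geq p_{0} := \max \{ p_{1}, \, 8b/\epsilon, \, (d+4)^{24n} \} \qquad \textrm{and} \qquad q \geq p^{p}.
\end{equation}

\subsection{Set-up}

The $F_{j}$ and the maximal minors of $J$ have degree at most $\sum d_{i}$, and their only common zero is the origin. So the ideal they generate contains every monomial $x^{I}$ of degree $b$. Using adjugate matrices we obtain identities
\begin{equation} \label{eq:null}
x^{I} \cdot \mathrm{Id}_{c} = JC_{I} + \Big( \sum_{j} \omega_{Ij}F_{j} \Big) \mathrm{Id}_{c}.
\end{equation}
Here $C_{I}$ is an $n \times c$ matrix whose $i$th column consists of forms of degree $b - d_{i} + 1$, and $\omega_{Ij}$ is a form of degree $b - d_{j}$.

By Theorem \ref{theo:charp} we can choose a non-constant form $\Phi$, a finite set of places $S$, and an effective divisor $A_{0}$ supported on $S$ such that:
\begin{itemize}
\item the coefficients of $F$, $\Phi$, $C_{I}$ and $\omega_{Ij}$ lie in $L(A_{0})$, and
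\item for $w \notin S$ the reduction $X_{w}$ is a complete intersection not contained in $\{ \Phi = 0 \}$, and every geometric point of $\widehat{X}_{w}$ with $\Phi \neq 0$ is $\epsilon$-good.
\end{itemize}
We set $U = X \cap \{ \Phi \neq 0 \}$. We are free to enlarge $S$.

\begin{notation} \label{nota:box}
A \emph{box} is a product $\Omega = \prod_{w} \Omega_{w}$ of the following form. For $w \notin S$ we have $\Omega_{w} = \OO_{w}^{n}$. For $w \in S$ the set $\Omega_{w}$ is the class of a primitive vector modulo $\pi_{w}^{n_{w}}$, where $n_{w} \geq 1$. We put $\fn = \sum_{w \in S} n_{w}w$.

Let $v \notin S$ be a place of degree $\nu$ and let $\xi \in \widehat{X}_{v}(\FF_{v})$ satisfy $\Phi(\xi) \neq 0$. We write $\Omega^{\xi}$ for the set obtained from $\Omega$ by replacing $\Omega_{v}$ with the residue class $\xi$. Let $\ba$ be an id\`ele, set $A = -\operatorname{div}(\ba)$, and let $e = \deg A$. Our goal is to estimate
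\begin{equation*}
N^{\xi} = \# \{ x \in K^{n} \cap \ba\Omega^{\xi} \mid F(x) = 0 \}.
\end{equation*}
After multiplying $\ba$ by an element of $K^{\times}$ we may assume that $\ba_{v} \equiv 1 \bmod \pi_{v}$.

Implied constants may depend on $K, F, \Phi, S, A_{0}, \Omega$ but not on $\ba, v, \xi$. We always assume that $\nu/e$ is small in terms of the same data.
\end{notation}

By Riemann--Roch, $V = K^{n} \cap \ba\Omega^{\xi}$ is a coset $x^{0} + L(A - \fn - v)^{n}$ in $L(A)^{n}$. Set $A_{i} = d_{i}A + A_{0}$, so that $F_{i}(V) \subset L(A_{i} - v)$. Choose a divisor $M$ prime to $v$ of degree $m = \lfloor e/2p \rfloor$ and set $H = \bigoplus_{i} L(A_{i} - pM - v)$. We regard $V$, $L(M)$ and $H$ as affine spaces over $\FF_{q}$ and define
\begin{equation*}
Y = \{ (x,D,h) \in V \times L(M) \times H \mid F(x) = D^{p}h \}, \qquad Y' = Y \cap \{ D \in L(M-v) \}.
\end{equation*}
The rest of this section is devoted to the following equidistribution statement.

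\begin{theorem} \label{theo:equi}
We have $\left| \# Y(\FF_{q}) - q^{\nu} \# Y'(\FF_{q}) \right| \leq q^{re + \dim H - e/8p + O(\nu)}$.
\end{theorem}

\subsection{Rescaling the base curve}

We now work over $k = \overline{\FF}_{q}$, where $v$ splits as $v_{1} + \ldots + v_{\nu}$. Let $Y_{j} \subset Y$ be the locus where $D$ vanishes at $v_{1},\ldots,v_{j}$. Fix $1 \leq j \leq \nu$ and set
\begin{equation*}
o = v_{j}, \quad v' = v - o, \quad M' = M - \sum_{i<j} v_{i}, \quad A' = A - \fn - v', \quad H_{i} = A_{i} - pM - v'.
\end{equation*}
We write $\xi$ also for its conjugate $x^{0}(o)$, which is an $\epsilon$-good vector for the fiber $X_{o}$. We will realize $Y_{j-1}$ as a slice of a cone.

\begin{construction} \label{cons:rees}
A uniformizer $\pi$ at $o$ embeds $k(B)$ in $k((\pi))$. Let $Z$ be a divisor prime to $o$. The space $\bigcup_{i} L(Z + io)$ has a basis of series $y_{i} = \pi^{i} + \ldots$ of distinct orders $i$. By Riemann--Roch these orders are at most $\deg Z$ and include every integer $i \leq \deg Z - 2g$. Set
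\begin{equation*}
\widetilde{y}_{i} = s^{-i}y_{i}(sz) \in z^{i} + sz^{i+1}k[s][[z]].
\end{equation*}
For a $k[s]$-algebra $\Lambda$, let $\sL(Z) \subset \Lambda((z))$ be the free $\Lambda$-module spanned by the $\widetilde{y}_{i}$. It contains $s^{-i}y(sz)$ for every $y$ in the space above of order at least $i$. Hence it is independent of the basis, it increases with $Z$, and
\begin{equation*}
\sL(Z) \cdot \sL(Z') \subset \sL(Z+Z').
\end{equation*}
For any module of Laurent series, a superscript $+$ denotes the submodule with entries in $z\Lambda[[z]]$. Thus $\sL(Z)^{+}$ is free on the $\widetilde{y}_{i}$ with $i \geq 1$.

We substitute $\pi = sz$ in the coefficients of $F$ and of \eqref{eq:null}, and we put $s = \sigma^{p+1}$. Let $\cI$ be the affine scheme whose $\Lambda$-points are the tuples $(\sigma,x,D,h)$ with $\sigma \in \Lambda$ and
\begin{equation*}
x \in x^{0}(sz) + (\sL(A')^{+})^{n}, \qquad D \in \sL(M') \cap \Lambda[[z]], \qquad h \in \sH := \bigoplus_{i} \sL(H_{i})^{+}
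\end{equation*}
such that $F(x) = D^{p}h$. Its coordinates are $\sigma$ and the coefficients of the $\widetilde{y}_{i}$. Give $\sigma$ weight $1$. Give the coefficient of $\widetilde{y}_{i}$ weight $(p+1)i$ in $x$, weight $(p+1)i+1$ in $D$, and weight $(p+1)i - p$ in $h$. These weights are positive. If $z$ has weight $-(p+1)$ then $x, D, h$ have weights $0, 1, -p$, so the equation is homogeneous. Therefore $\cI$ is a cone.

The coordinate $\lambda = D(0)$ has weight $1$. The slice $\sigma = 1$ is $Y_{j-1}$, and $\lambda$ cuts out $Y_{j}$ in it.
\end{construction}

A point of $\cI$ with $\sigma = 0$ and $h = 0$ is determined by a vector $\overline{x} \in Q_{e}(\xi)$ and a polynomial $\overline{D}$ of degree at most $m$. Write $\overline{x} = \overline{T}x'$ as in Notation \ref{nota:Q}. Let $\beta$ be the number of base points and let $f$ be the morphism of degree $e' = e - \beta$ defined by $x'$. The number of base points shared with $\overline{D}$ is
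\begin{equation*}
\beta' = \deg \gcd( z^{-\beta}\overline{T}, z^{-m}\overline{D} ) \leq \beta,
\end{equation*}
where the gcd and its degree are taken in the polynomial ring $k[z^{-1}]$. Finally set $G = 2A_{0} + \fn + v'$ and $\gamma = \nu + \deg G + 4g$. Note that $\gamma = O(\nu)$.

\subsection{Local splitting}

The following statement is the key step. Its proof is a global version of Tougeron's implicit function theorem \cite{Tou68}.

\begin{proposition} \label{prop:split}
Let $y$ be a point of $\cI$ with $\sigma = \lambda = 0$ and $h = 0$. Suppose that
\begin{equation*}
\beta \leq 2m, \qquad \mu(f) > \epsilon e', \qquad \textrm{and} \qquad \beta' \leq m - \gamma.
\end{equation*}
Then $\cI$ is split at $y$.
\end{proposition}

Let $(\Lambda,\mathfrak{m})$ be the henselian local ring of $\cI \times \Aff^{1}_{t}$ at $(y,0)$ and let $(\sigma,x,D,h)$ be the tautological $\Lambda$-point. A bar denotes reduction modulo $\mathfrak{m}$. The reduction of $\sL(Z)$ contains every Laurent polynomial with exponents at most $\deg Z - 2g$.

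\begin{lemma} \label{lemm:lift}
Let $\mathsf{N} = \sum_{i} \sL(Z_{i})u_{i}$ be a finite sum, where $u_{i} \in \Lambda[[z]]$ and some $u_{i}$ is a unit. Suppose that the reduction of $\mathsf{N}$ contains $P_{1} \cdot k[z^{-1}]$, where $P_{1} \in k[z]$ and $P_{1}(0) = 1$. Then $\mathsf{N} + z\Lambda[[z]] = \Lambda((z))$, and $\mathsf{N}$ contains a power series with constant term $1$ which reduces to $P_{1}$.
\end{lemma}

\begin{proof}
Each module $\Lambda((z))/(\sL(Z_{i}) + z\Lambda[[z]])$ is finitely generated. Since some $u_{i}$ is a unit, so is $\Lambda((z))/(\mathsf{N} + z\Lambda[[z]])$. As $\Lambda$ is Noetherian we have $\Lambda((z))/\mathfrak{m}\Lambda((z)) = k((z))$, and the first claim follows from Nakayama's lemma. For the second, take $u \in \mathsf{N}$ reducing to $P_{1}$. Then $u - P_{1} \in \mathfrak{m}\mathsf{N} + \mathfrak{m}z\Lambda[[z]]$, and we subtract the first summand from $u$.
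\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
\emph{Step 1: functions vanishing at the base points.}
Choose a divisor $E'$ prime to $o$ of degree $\beta + \deg G + 2g$. The reduction of $\sL(E' - G - A)$ contains $z^{-e'}k[z^{-1}]$, and the entries of $z^{-e'}x'$ generate the unit ideal of $k[z^{-1}]$. By Lemma \ref{lemm:lift} there is a unit of $\Lambda[[z]]$ reducing to $\overline{T}$ of the form
\begin{equation*}
T = \sum_{i} a_{i}x_{i} \in \sL(E'), \qquad a_{i} \in \sL(E' - G - A).
\end{equation*}
The reduction of $\sL(M'-E')T + \sL(0)D$ contains $z^{m-\gamma}$ times the ideal $(z^{-\beta}\overline{T}, z^{-m}\overline{D})$ of $k[z^{-1}]$. This ideal has a generator $z^{-\beta'}P_{1}$ with $P_{1} \in k[z]$ and $P_{1}(0)=1$. Since $\beta' \leq m - \gamma$, Lemma \ref{lemm:lift} gives
\begin{equation} \label{eq:P}
P \in \sL(M'-E')T + \sL(0)D \subset \sL(M') \quad \textrm{with} \quad P \in 1 + z\Lambda[[z]].
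\end{equation}
Set $E = bE'$ and $\Theta = T^{b} \in \sL(E)$. Also set $l = \deg(A' - 2E) - 2g$. We have $2b\beta \leq 2be/p \leq \epsilon e/4$ and $\nu/e$ is small, so
\begin{equation} \label{eq:l}
l \geq e - \epsilon e/3 \geq pm \qquad \textrm{and} \qquad \deg(H_{i} - 2E) - 2g \geq l + (d_{i}-1)e - pm.
\end{equation}

\emph{Step 2: inverting the linearized equation with poles.}
For $j = 1,2$ define
\begin{equation*}
\sS_{j} = \sL(A' - jE)^{n} \oplus \bigoplus_{i} \sL(H_{i} - jE), \qquad \sT_{j} = \bigoplus_{i} \sL(A_{i} - jE).
\end{equation*}
The matrix $\Psi(u,w) = J(x)u + D^{p}w$ maps $\sS_{j}$ to $\sT_{j}$. Expand $\Theta = (\sum a_{i}x_{i})^{b}$, apply \eqref{eq:null}, and use $F(x) = D^{p}h$. This gives
\begin{equation*}
\Theta \cdot \mathrm{Id}_{c} = J(x)C + D^{p}\omega \cdot \mathrm{Id}_{c}.
\end{equation*}
A product of $b$ of the $a_{i}$ lies in $\sL(E - G - bA)$. By the choice of $G$, the $i$th column of $C$ therefore has entries in $\sL(E + A' - A_{i})$. Likewise $\omega \in \sL(E + H_{i} - A_{i})$, where the divisor is independent of $i$. Thus $\Gamma(\eta) = (C\eta,\omega\eta)$ maps $\sT_{2}$ to $\sS_{1}$ and satisfies $\Psi\Gamma = \Theta$. The matrix $\Pi = \Theta - \Gamma\Psi$ maps $\sS_{2}$ to $\sS_{1}$ and satisfies $\Psi\Pi = 0$.

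\emph{Step 3: removing the poles.}
Let $\sK$ be the kernel of $\Psi$ on $\Lambda((z))^{n+c}$. Since $J(\xi)$ has rank $c$, the matrix $\Psi$ is split surjective over $\Lambda[[z]]$. We claim that
\begin{equation} \label{eq:syz}
\sK = \sK^{+} + \Pi\sS_{2}.
\end{equation}
On $\sK$ the matrix $\Pi$ acts as the unit $\Theta$, so it maps $\Lambda((z))^{n+c}$ onto $\sK$. It maps $z^{N}\Lambda[[z]]^{n+c}$ into $\sK^{+}$ for large $N$. Hence $\sK/(\sK^{+} + \Pi\sS_{2})$ is finitely generated, and it suffices to prove \eqref{eq:syz} modulo $\mathfrak{m}$.

Consider the vector bundle on $\PP^{1}$ given by
\begin{equation*}
\mathcal{K} = \ker \Big( \overline{\Psi} : \OO(l)^{n} \oplus \bigoplus_{i} \OO(l + (d_{i}-1)e - pm) \to \bigoplus_{i} \OO(l + (d_{i}-1)e) \Big).
\end{equation*}
Its subsheaf $\{ w = 0 \}$ is $f^{*}\cE(l-e')$. This has no negative summand, because $\mu(f) > \epsilon e/2 \geq e - l$. The quotient contains all $w$ such that $w_{i}$ vanishes on $d_{i}-1$ times the base divisor of $\overline{x}$. These form a subsheaf $\bigoplus_{i} \OO(l + (d_{i}-1)e' - pm)$ of full rank, again with no negative summand. So $H^{1}(\mathcal{K}(-1)) = 0$.

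This vanishing says that $\overline{\sK}$ is spanned by $\overline{\sK}{}^{+}$ and the sections of $\mathcal{K}$ over $\PP^{1} \backslash \{ 0 \}$. These sections lie in the reduction of $\sS_{2}$ by \eqref{eq:l}, and $\overline{\Pi}$ multiplies them by the unit $\overline{\Theta}$ of $k[[z]]$. This proves \eqref{eq:syz}.

Now let $\eta \in \sT_{2}^{+}$. Since $\Psi$ is surjective over $\Lambda[[z]]$, we have $\Gamma\eta \in \sK + z\Lambda[[z]]^{n+c}$. By \eqref{eq:syz} we can modify $\Gamma\eta$ by an element of $\Pi\sS_{2}$ so that it lies in $\sS_{1}^{+}$. As $\sT_{2}^{+}$ is free, we obtain a linear map $\eta \mapsto (u(\eta),w(\eta))$ from $\sT_{2}^{+}$ to $\sS_{1}^{+}$ such that
\begin{equation*}
J(x)u(\eta) + D^{p}w(\eta) = \Theta\eta.
\end{equation*}
Taylor expansion now gives
\begin{equation} \label{eq:taylor}
F(x + \Theta u(\eta)) = D^{p}\big( h - \Theta w(\eta) \big) + \Theta^{2}\big( \eta + R(\eta) \big),
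\end{equation}
where $R : \sT_{2}^{+} \to \sT_{2}^{+}$ is a polynomial map with no constant or linear term. Indeed, the part of $R_{i}$ of degree $j \geq 2$ lies in $\sL((j-2)E + A_{0} + (d_{i}-j)A + j(A-E)) = \sL(A_{i} - 2E)$.

\emph{Step 4: applying Frobenius.}
Taking $p$th powers in \eqref{eq:P} and using $p \geq 2b$ shows that
\begin{equation*}
P^{p} \in \Theta^{2}\sL(pM' - 2E) + D^{p}\sL(0).
\end{equation*}
So for $h' \in \sH$ we can write $P^{p}h' = \Theta^{2}\eta_{1} + D^{p}w_{1}$ with $\eta_{1} \in \sT_{2}$ and $w_{1} \in \bigoplus_{i} \sL(H_{i})$. By \eqref{eq:l} we have $\Theta^{2}\sL(H_{i} - 2E) + z\Lambda[[z]] = \Lambda((z))$. We can therefore move a multiple of $\Theta^{2}D^{p}$ from the second term to the first and assume that $w_{1} \in \sH$. Then $\eta_{1} \in \sT_{2}^{+}$ automatically. As $\sH$ is free, we may take $\eta_{1}$ and $w_{1}$ linear in $h'$. Hence
\begin{equation} \label{eq:frob}
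(D + tP)^{p}h' = D^{p}\big( h' + t^{p}w_{1}(h') \big) + \Theta^{2}t^{p}\eta_{1}(h').
\end{equation}

\emph{Step 5: Hensel's lemma.}
The expressions \eqref{eq:taylor} and \eqref{eq:frob} agree if $(\eta,h') \in \sT_{2}^{+} \oplus \sH$ satisfies
\begin{equation*}
\eta + R(\eta) = t^{p}\eta_{1}(h'), \qquad h' + t^{p}w_{1}(h') = h - \Theta w(\eta).
\end{equation*}
This is a square polynomial system on a finite free $\Lambda$-module. Modulo $t$ it has the solution $(0,h)$, at which its Jacobian is unipotent. So it has a solution congruent to $(0,h)$ modulo $t$. Then
\begin{equation*}
(\sigma, \ x + \Theta u(\eta), \ D + tP, \ h', \ t)
\end{equation*}
is a $\Lambda$-point of $\cI \times \Aff^{1}$.

The corresponding endomorphism of $\Lambda$ fixes $t$ and is the identity modulo $t$. It is surjective on the completion, hence bijective there. So it comes from an \'etale map from an \'etale neighborhood of $(y,0)$ to $\cI \times \Aff^{1}$. This map preserves $\sigma$ and pulls $\lambda$ back to $\lambda + t$. Restricting it over $\{ \lambda = t \} \cong \cI$ identifies $\cI$ \'etale locally with $(\cI \cap \{ \lambda = 0 \}) \times \Aff^{1}$, as required.
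\end{proof}

\subsection{Comparing point counts}

\begin{proof}[Proof of Theorem \ref{theo:equi}]
Since $\xi$ is $\epsilon$-good and $r \geq 3$, the locus in $Q_{e}(\xi)$ with $\beta$ base points has dimension at most $re - 2\beta + O(1)$. Cutting $\cI$ by $\sigma = 0$ and $h = 0$ therefore gives
\begin{equation*}
\dim \cI \leq re + m + \dim H + O(1).
\end{equation*}
By Proposition \ref{prop:split}, a pair $(\overline{x},\overline{D})$ in $\Sigma \cap \{ \sigma = 0, h = 0 \}$ is of one of three types.
\begin{enumerate}
\item $\beta > 2m$. These pairs have dimension at most $re - 3m + O(1)$.
\item $\mu(f) \leq \epsilon e'$. These pairs have dimension at most $(r-\epsilon)e + m + O(1)$, and $\epsilon e \geq 3m$.
\item $\beta' > m - \gamma$. Then $\beta > m - \gamma$. For fixed $\overline{x}$ there are finitely many possibilities for the gcd, so $\overline{D}$ moves in dimension at most $\gamma$. These pairs have dimension at most $re - 2m + O(\nu)$.
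\end{enumerate}
Thus $\dim \Sigma \leq re - 2m + \dim H + O(\nu)$.

The action $(D,h) \mapsto (tD,t^{-p}h)$ trivializes $\lambda : Y_{j-1} \to \Aff^{1}$ over $\Gm$. So Proposition \ref{prop:gysin} applies for every $j$. Composing the $\nu$ Gysin maps, we find that the Frobenius equivariant map $H^{i}_{c}(Y')(-\nu) \to H^{i+2\nu}_{c}(Y)$ is an isomorphism for
\begin{equation*}
i \geq 2(re + \dim H) - m + O(\nu).
\end{equation*}
These degrees cancel in the trace formula for $\# Y(\FF_{q}) - q^{\nu}\# Y'(\FF_{q})$. By \cite{Del80}, each remaining eigenvalue has absolute value at most $q^{re + \dim H - e/4p + O(\nu)}$.

It remains to count the eigenvalues. Replacing the coordinates of $D$ by their $p$th powers is a universal homeomorphism. After doing so, $Y$ and $Y'$ are defined by equations of degree at most $d$, and the total number of variables and equations is at most $3ne + O(1)$. By Lemma \ref{lemm:betti} and \eqref{eq:pq}, the sums of their Betti numbers are $O((d+4)^{3ne}) = O(q^{e/8p})$.
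\end{proof}

\section{Counting rational points}

We now evaluate the two counts in Theorem \ref{theo:equi} and deduce Theorem \ref{theo:main}. We keep the assumptions of Section \ref{sect:aux}.

\subsection{Local densities}

For $w \notin S$ set $\rho_{w}(j) = q_{w}^{cj}\vol \{ y \in \OO_{w}^{n} \mid F(y) \equiv 0 \bmod \pi_{w}^{j} \}$.

\begin{lemma} \label{lemm:density}
Let $w \notin S$. Then $\fS_{w}(\OO_{w}^{n}) = (1 - q_{w}^{-r})^{-1}\tau_{w}(X(K_{w})) = 1 + O(q_{w}^{-3/2})$. For $j \geq 1$ we have $\rho_{w}(j) = \fS_{w}(\OO_{w}^{n}) + O(q_{w}^{-2j/d})$.
\end{lemma}

\begin{proof}
We first bound the dimensions of some jet schemes, by a standard induction (compare \cite{Mus01}). For integers $j_{i}$, we claim that the congruences $F_{i}(y) \equiv 0 \bmod \pi_{w}^{j_{i}}$ define a cone of codimension at least $\sum \max \{ j_{i},0 \}$ in the coefficients of $y$. We induct on $\max j_{i}$, which we may assume is positive. By Krull's theorem it suffices to treat the case where every $j_{i} \geq 1$. The primitive solutions have codimension $\sum j_{i}$ by smoothness. By induction the others have codimension at least $n + \sum (j_{i} - d_{i})$. This proves the claim.

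Set $\tau^{*} = \tau_{w}(X(K_{w})) = q_{w}^{c-n}\#\widehat{X}_{w}(\FF_{w})$. Since $\dim X \geq 3$, we have $\tau^{*} = 1 + O(q_{w}^{-3/2})$ by \cite[Th\'eor\`eme 8.1]{Del74}. Let $a_{0} = \lceil j/d \rceil$. By Hensel's lemma the vectors of valuation $a < a_{0}$ contribute exactly $q_{w}^{-ra}\tau^{*}$ to $\rho_{w}(j)$. By the claim and B\'ezout's theorem, the remaining vectors contribute at most
\begin{equation*}
q_{w}^{cj - na_{0}} \cdot d^{cj} q_{w}^{-\sum (j - a_{0}d_{i})} = d^{cj}q_{w}^{-ra_{0}} \leq q_{w}^{-2j/d}.
\end{equation*}
Here we used $q \geq d^{cd}$. The lemma follows by summing over $a$.
\end{proof}

\subsection{The Hardy--Littlewood formula}

We write $\fS(\Omega) = \prod_{w} \fS_{w}(\Omega_{w})$, and similarly for $\Omega^{\xi}$. We also set $\Delta_{e} = q^{re + (n-c)(1-g)}$.

\begin{proposition} \label{prop:based}
In the setting of Notation \ref{nota:box} we have
\begin{equation*}
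\left| N^{\xi}/\Delta_{e} - \fS(\Omega^{\xi}) \right| \leq q^{-e/8p + O(\nu)}.
\end{equation*}
\end{proposition}

\begin{proof}
For $w \in S \cup \{ v \}$ let $t_{w}$ be the coefficient of $w$ in $v - A_{0}$. At these places we define
\begin{equation*}
\rho_{w}(j) = q_{w}^{c(t_{w}+j)} \vol \{ y \in \Omega^{\xi}_{w} \mid F(y) \in \pi_{w}^{t_{w}+j}\OO_{w}^{c} \}.
\end{equation*}
Since $X$ is smooth and $0 \notin \Omega^{\xi}_{w}$, this is constant for large $j$. For $w = v$ it equals $q_{v}^{c-n}$ for all $j \geq 0$.

For an effective divisor $Z = \sum Z_{w}w$ put $\rho(Z) = \prod_{w} \rho_{w}(pZ_{w})$. Then $\rho(Z) = \sum_{0 \leq Z' \leq Z} \alpha(Z')$, where $\alpha(Z) = \prod_{w} \alpha_{w}(Z_{w})$ with
\begin{equation*}
\alpha_{w}(0) = \rho_{w}(0), \qquad \alpha_{w}(j) = \rho_{w}(pj) - \rho_{w}(p(j-1)) \quad (j \geq 1).
\end{equation*}
Note that $\alpha(Z) = 0$ unless $Z$ is prime to $v$. Since $p \geq 2d$, Lemma \ref{lemm:density} gives $\alpha_{w}(j) = O(q_{w}^{-3j/2})$ for $j \geq 1$. Therefore
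\begin{equation} \label{eq:tail}
\sum_{Z} \alpha(Z) = \fS(\Omega^{\xi}) \qquad \textrm{and} \qquad \sum_{Z} |\alpha(Z)| \, q^{\deg(Z)/4} = O(1).
\end{equation}

The fiber of $Y$ over $D=0$ has $q^{\dim H}N^{\xi}$ points. Let $D \in L(M)$ be non-zero and set $Z = \operatorname{div}(D) + M$. The fiber over $D$ consists of those $x \in V$ with $F_{i}(x) \in L(A_{i} - v - pZ)$ for all $i$. This is a condition on $\ba^{-1}x$ modulo $\fn + v + pZ$. Since $pm \leq e/2$, Riemann--Roch shows that $\ba^{-1}V$ is exactly equidistributed among the residue classes of $\Omega^{\xi}$ for this modulus. We have
\begin{equation*}
\# V = q^{n(e+1-g)}\vol(\Omega^{\xi}), \qquad \dim H = \sum_{i} (d_{i}e + \deg A_{0} - pm - \nu + 1 - g).
\end{equation*}
So the fiber over $D$ has $q^{n(e+1-g) - c(\nu - \deg A_{0} + pm)}\rho(Z) = q^{\dim H}\Delta_{e}\rho(Z)$ points. Summing over $D$ gives
\begin{equation*}
\frac{\# Y(\FF_{q}) - q^{\nu}\# Y'(\FF_{q})}{q^{\dim H}} = (1 - q^{\nu})N^{\xi} + \Delta_{e}\sum_{Z} \alpha(Z)\theta(Z),
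\end{equation*}
where
\begin{equation*}
\theta(Z) = \big( \# L(M-Z) - 1 \big) - q^{\nu}\big( \# L(M - v - Z) - 1 \big).
\end{equation*}
By Riemann--Roch, $\theta(Z) = q^{\nu} - 1$ when $\deg Z \leq m - \nu - 2g$, and $|\theta(Z)| \leq q^{O(\nu)}$ otherwise. By \eqref{eq:tail} the last sum differs from $(q^{\nu}-1)\fS(\Omega^{\xi})$ by at most $q^{-m/4 + O(\nu)}$. We conclude by Theorem \ref{theo:equi}.
\end{proof}

We remove the condition at $v$ by averaging over places of large degree.

\begin{theorem} \label{theo:hl}
Let $\Omega$ be a box. There is a $\delta > 0$ such that for every id\`ele $\ba$, with $e = -\deg \operatorname{div}(\ba)$, we have
\begin{equation*}
N(\ba\Omega) := \# \{ x \in K^{n} \cap \ba\Omega \mid F(x) = 0, \ \Phi(x) \neq 0 \} = \fS(\Omega)\Delta_{e} + O(q^{(r-\delta)e}).
\end{equation*}
\end{theorem}

\begin{proof}
The count vanishes for $e<0$ and is bounded for bounded $e$, so we may assume that $e$ is large. Take $\nu = \lfloor \delta_{1}e \rfloor$ for a small $\delta_{1} > 0$. For a place $v \notin S$ of degree $\nu$, let $N_{v}$ count those $x$ above for which $\Phi(\ba_{v}^{-1}x)$ is a unit at $v$. This is the sum of $N^{\xi}$ over the $q_{v}^{n-c}(1 + O(q^{-\nu}))$ admissible vectors $\xi$. If $\delta_{1}$ is small enough, Proposition \ref{prop:based} and Lemma \ref{lemm:density} give
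\begin{equation*}
N_{v}/\Delta_{e} = \fS(\Omega) + O(q^{-\nu}).
\end{equation*}
For each $x$ counted by $N(\ba\Omega)$, the value $\Phi(x)$ is a non-zero section of a line bundle of degree $O(e)$. It therefore vanishes at $O(e/\nu)$ places of degree $\nu$, whereas the number of such places is asymptotic to $q^{\nu}/\nu$. So the average of $N_{v}$ over $v$ is $N(\ba\Omega)(1 + O(eq^{-\nu}))$. The theorem follows with $\delta = \delta_{1}/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We take $p_{0}$ as in \eqref{eq:pq} and $U = X \cap \{ \Phi \neq 0 \}$. Enlarge $S$ so that $W$ is defined by conditions at $S$. At these places, the primitive vectors lying over $W$ are the zeros of $F$ in a finite disjoint union of boxes.

Choose id\`eles $\ba$ representing the $h_{K}$ divisor classes of degree $e$. Each point of height $e$ is represented by exactly $q-1$ pairs $(\ba,x)$ such that $x \in K^{n}$ and $\ba^{-1}x$ is primitive at every place. Fix $\ba$ and one of the boxes $\Omega$. By M\"obius inversion, the number of $x$ counted by $N(\ba\Omega)$ for which $\ba^{-1}x$ is primitive everywhere is
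\begin{equation*}
\sum_{Z} (-1)^{\# Z} N(\pi_{Z}\ba\Omega).
\end{equation*}
Here $Z$ runs over reduced divisors prime to $S$, $\# Z$ is the number of places in $Z$, and $\pi_{Z}$ is the id\`ele with component $\pi_{w}$ at these places and $1$ elsewhere. Apply Theorem \ref{theo:hl}, where we may assume $\delta \leq 1$. Since $r - \delta > 1$ the errors are summable, and we obtain
\begin{equation*}
\Delta_{e} \, \fS(\Omega) \prod_{w \notin S} (1 - q_{w}^{-r}) + O(q^{(r-\delta)e}).
\end{equation*}
By Lemma \ref{lemm:density} the factor at $w \notin S$ is $\tau_{w}(X(K_{w}))$. Summing over the boxes and over $\ba$, and dividing by $q-1$, gives $\tau(W)q^{re} + O(q^{(r-\delta)e})$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque}, 100, 1982.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.}, 23:405--468, 2010.

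\bibitem[Bir62]{Bir62} B.~J. Birch. Forms in many variables. \emph{Proc. Roy. Soc. Ser. A}, 265:245--263, 1962.

\bibitem[BS20]{BS20} T.~Browning and W.~Sawin. A geometric version of the circle method. \emph{Ann. of Math.}, 191:893--948, 2020.

\bibitem[Bur26]{Bur26} A.~Burel. Equidistribution of curves in hypersurfaces of low degree. arXiv:2611.17120, 2026.

\bibitem[BV15]{BV15} T.~Browning and P.~Vishe. Rational points on cubic hypersurfaces over $\FF_{q}(t)$. \emph{Geom. Funct. Anal.}, 25:671--732, 2015.

\bibitem[BVY24]{BVY24} T.~Browning, P.~Vishe, and S.~Yamagishi. Rational curves on complete intersections and the circle method. arXiv:2404.11123, 2024.

\bibitem[Del74]{Del74} P.~Deligne. La conjecture de Weil. I. \emph{Publ. Math. IH\'ES}, 43:273--307, 1974.

\bibitem[Del80]{Del80} P.~Deligne. La conjecture de Weil. II. \emph{Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[DFI93]{DFI93} W.~Duke, J.~Friedlander, and H.~Iwaniec. Bounds for automorphic $L$-functions. \emph{Invent. Math.}, 112:1--8, 1993.

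\bibitem[FMT89]{FMT89} J.~Franke, Yu.~I. Manin, and Y.~Tschinkel. Rational points of bounded height on Fano varieties. \emph{Invent. Math.}, 95:421--435, 1989.

\bibitem[HL24]{HL24} M.~Hase-Liu. A higher genus circle method and an application to geometric Manin's conjecture. arXiv:2402.10498, 2024.

\bibitem[HL26a]{HL26a} M.~Hase-Liu. Birch's theorem over function fields with quadratically many variables. arXiv:2608.27285, 2026.

\bibitem[HL26b]{HL26b} M.~Hase-Liu. The asymptotic in Waring's problem over function fields beyond twice the degree. arXiv:2609.11888, 2026.

\bibitem[Hoo91]{Hoo91} C.~Hooley. On the number of points on a complete intersection over a finite field. With an appendix by N.~M. Katz. \emph{J. Number Theory}, 38:338--358, 1991.

\bibitem[JLR26]{JLR26} E.~Jovinelly, B.~Lehmann, and E.~Riedl. Finding large families of rational curves through Bend-and-Break. arXiv:2608.27696, 2026.

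\bibitem[Kat01]{Kat01} N.~M. Katz. Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.}, 7:29--44, 2001.

\bibitem[Kol96]{Kol96} J.~Koll\'ar. \emph{Rational curves on algebraic varieties}. Springer, 1996.

\bibitem[Lee11]{Lee11} S.~A. Lee. Birch's theorem in function fields. arXiv:1109.4953, 2011.

\bibitem[LRT24]{LRT24} B.~Lehmann, E.~Riedl, and S.~Tanimoto. Codimension of jumping loci. arXiv preprint, 2024.

\bibitem[Mus01]{Mus01} M.~Musta\c{t}\u{a}. Jet schemes of locally complete intersection canonical singularities. \emph{Invent. Math.}, 145:397--424, 2001.

\bibitem[Pey95]{Pey95} E.~Peyre. Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano. \emph{Duke Math. J.}, 79:101--218, 1995.

\bibitem[Pey12]{Pey12} E.~Peyre. Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie. \emph{Acta Arith.}, 152:185--216, 2012.

\bibitem[Pey17]{Pey17} E.~Peyre. Libert\'e et accumulation. \emph{Doc. Math.}, 22:1615--1659, 2017.

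\bibitem[Saw26]{Saw26} W.~Sawin. The asymptotic in Waring's problem over function fields via a singular locus in the circle method. \emph{Geom. Funct. Anal.}, 36:642--706, 2026.

\bibitem[Tia17]{Tia17} Z.~Tian. Hasse principle for three classes of varieties over global function fields. \emph{Duke Math. J.}, 166:3349--3424, 2017.

\bibitem[Tou68]{Tou68} J.-C. Tougeron. Id\'eaux de fonctions diff\'erentiables. I. \emph{Ann. Inst. Fourier}, 18:177--240, 1968.

\bibitem[TX26]{TX26} Z.~Tian and Z.~Xu. Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties. arXiv:2612.03876, 2026.

\bibitem[Xu26]{Xu26} Z.~Xu. Free rational curves on singular Fano varieties. arXiv:2611.30137, 2026.

\end{thebibliography}

\end{document}
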